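\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Heights in Noether--Lefschetz loci]{Lower bounds for heights \\ in Noether--Lefschetz loci}
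\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds, in terms of its degree, for the height of an algebraic parameter at which a smooth projective family acquires a new algebraic cycle.
For an arbitrary family the bound is logarithmic, and this is best possible.
It is a power of the degree when the monodromy is large and the intersection is unlikely, as in a Lefschetz pencil of surfaces of degree at least five.
Both bounds come from congruences satisfied, modulo all large primes, by the truncated Taylor series of the flat section through a cycle class.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Legendre curve $y^2=x(x-1)(x-\lambda)$ has complex multiplication for infinitely many algebraic $\lambda$, and at those values the Picard number of its square rises from three to four.
If the endomorphism ring is the order of prime conductor $l$ in $\Z[i]$, then the degree of $\lambda$ has the order of magnitude of $l$, and its height has that of $\log l$, see~\cite{NT}.
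The height of an arbitrary algebraic number puts no bound on its degree, but for these special numbers it does.

Special parameters occur in any smooth projective family $X\to S$ over a smooth variety defined over $\Qb\subset\C$.
We call $s\in S(\Qb)$ {\em exceptional} if the fibre $X_s$ carries an algebraic cycle whose cohomology class has an infinite orbit under monodromy.
For divisors this describes the Noether--Lefschetz locus, where the Picard number exceeds its generic value.
Exceptional points are often dense in $S(\C)$, but they are sparse in several arithmetic senses.
Terasoma~\cite{Te} and Andr\'e~\cite{An96} avoided them by means of Hilbert's irreducibility theorem.
Masser~\cite{Ma} counted those of bounded degree and height where an abelian variety gains endomorphisms, and the work of Cadoret and Tamagawa~\cite{CT} shows that a curve has only finitely many of bounded degree.
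Maulik and Poonen~\cite{MP} proved that the Noether--Lefschetz locus is $p$-adically nowhere dense among the points of good reduction.
For Hodge classes in place of cycles see the recent paper~\cite{BBU}.

Those results leave open whether the height of an exceptional point must grow with its degree, and how fast.
The lower bounds for heights which we know of concern abelian varieties, and use special features of the Faltings height.
Isogeny classes of elliptic curves were treated in~\cite{NT,SU}.
Mocz~\cite{Mo} proved a Northcott property for abelian varieties with complex multiplication, assuming the conjectures of Colmez and Artin, and pointed to the analogous question for motives.
Kisin and Mocz~\cite{KM} proved one for isogeny classes, assuming the Mumford--Tate conjecture.
In the opposite direction, Andr\'e's method of $G$-functions~\cite{An89} bounds the height from above in terms of the degree in certain degenerating families.

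In this paper we answer the question for all families, and for cycles of any codimension.
It is enough to consider an open subset $S$ of the affine space $\A^d$ over a number field $F$.
Let $h(s)$ be the absolute logarithmic Weil height of $s$, and let $\omega(s)$ be the least degree of a nonzero polynomial over $F$ which vanishes at $s$.
Thus $\omega(s)=[F(s):F]$ when $d=1$.
We prove that every exceptional point satisfies
\begin{equation}\label{eq:log}
1+h(s)\ge c\log\omega(s),
\end{equation}
where $c>0$ depends only on the family.
The Legendre family shows that the logarithm cannot be improved in general.

Much more is true for unlikely intersections.
Suppose that the variable part of $H^{2k}(X_s)$ has dimension $w$, and that the Zariski closure of its monodromy group contains the special orthogonal group.
Let $\kappa$ be the dimension of its Hodge subspace $\Fil^{k+1}$, which is the number of conditions for a rational class to be of type $(k,k)$.
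If $\kappa>d$ we prove that
\begin{equation}\label{eq:power}
1+h(s)\ge c\,\omega(s)^{(\kappa-d)/(dw)}
\end{equation}
whenever $s$ is exceptional for a cycle of codimension $k$.
For example, in a Lefschetz pencil of quintic surfaces, a smooth member of Picard number greater than one whose parameter $s$ has degree $D$ satisfies $1+h(s)\ge cD^{3/52}$.

The proofs start from one observation.
Extend a cycle class to a formal flat section of de Rham cohomology, and discard the terms of degree $p$ or higher.
Modulo $p$, what remains lies in one step of the conjugate filtration, and that step is cut out by linear equations whose coefficients are polynomials on $S$ of degree only $O(p)$.
The equations are the same for all conjugates of $s$.
They make a certain nonzero determinant divisible by so many primes that its height, and hence that of $s$, has to be large.

Several tools are borrowed.
The action of Frobenius on cycle classes at almost all primes was studied by Ogus~\cite{Og}, and its effect on the flat sections through them by Lam and Litt~\cite{LL}, in the line of Katz's work~\cite{Ka72}.
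Combining almost all primes in a transcendence argument goes back to the algebraicity criteria of~\cite{CC,An89,Bo}.
Our determinant is an interpolation determinant in the sense of Laurent~\cite{La}, and we estimate it $p$-adically in the manner of Heath-Brown~\cite{HB}.

In Section~\ref{sec:facts} we collect the known facts about de Rham cohomology which we need.
Section~\ref{sec:conjugate} bounds the degree of the conjugate filtration, and Section~\ref{sec:congruences} derives the congruences for flat sections and shows that they are not trivial.
In Section~\ref{sec:det} we construct the determinant, which turns any supply of such congruences into an inequality for $h(s)$.
Taking powers of a single congruence gives Equation~\eqref{eq:log}, which is Theorem~\ref{thm:log}.
Using all of them together gives Equation~\eqref{eq:power}, which is Theorem~\ref{thm:power}.
Section~\ref{sec:applications} passes to an arbitrary base and gives examples.
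In particular, the exceptional points of bounded height are never Zariski dense.

We mention two limitations.
Our arguments need the Frobenius equation satisfied by a cycle class, and so they do not apply to arbitrary Hodge classes, except in $H^2$, where all of these are algebraic.
Also, when $d=1$ the Zilber--Pink conjecture~\cite{BKU} predicts that only finitely many points are exceptional in the situation of Equation~\eqref{eq:power}.
We do not prove that.
Our inequality would yield it from any upper bound for $h(s)$ by a smaller power of the degree.

\section{General facts on de Rham cohomology}\label{sec:facts}

In this section we fix the notation used up to Section~\ref{sec:power}, and recall the properties of the Gauss--Manin connection on which we rely.

Let $F\subset\Qb\subset\C$ be a number field, and let $S$ be a nonempty open subset of $\A^d_F$, with $d\ge1$ and coordinates $x=(x_1,\dots,x_d)$.
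Let $f:X\to S$ be smooth and projective of pure relative dimension $n$.
Its fibres need not be connected.
For a tuple $u$ of algebraic numbers, $h(u)$ denotes the height of the projective point $(1:u)$.
Fix a relatively ample class $\eta$ and an integer $k$ with $0\le 2k\le n$.

Equations~\eqref{eq:log} and~\eqref{eq:power} are trivial for points with bounded $\omega(s)$, and so we are free to remove a hypersurface from $S$.
We may therefore assume that $f$ extends to a smooth projective family over
\[
\cS=\Spec\OO_F[x,1/\Delta],\qquad 0\ne\Delta\in\OO_F[x],
\]
whose Hodge cohomology modules are free and whose Hodge spectral sequence degenerates.
We let $\cH$ be its relative de Rham cohomology in degree $2k$, with Hodge filtration $\Fil^i$, and we fix a basis of $\cH$, of cardinality $r$.
By the hard Lefschetz theorem we may assume that
\[
Q(u,v)=\tr(u\cup v\cup\eta^{n-2k})
\]
is a perfect pairing on $\cH$.
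Flat sections are the solutions of a system $\partial_iy=A_iy$, where $\partial_i=\partial/\partial x_i$, and we may assume that $\Delta A_i$ has entries in $\OO_F[x]$.
Differentiating repeatedly gives $\partial^\alpha y=A_\alpha y$ for each multi-index $\alpha$.
Constants $c,c_0,c_1,\dots$ are positive and depend only on these data.

Let $p$ be a large prime and let $W=W(\overline{\F}_p)$, with Frobenius automorphism $\sigma$.
For $t\in\cS(W)$ the fibre $H_t$ of $\cH$ is a crystalline cohomology group, and carries an injective $\sigma$-linear map $\Phi$.
A bar denotes reduction modulo $p$, and the reduction of a submodule of $H_t$ means its image in $H_t/pH_t$.
We will use the following facts.
\begin{itemize}
\item
Poincar\'e duality gives
\begin{equation}\label{eq:duality}
Q(\Phi u,\Phi v)=p^{2k}Q(u,v)^\sigma.
\end{equation}
\item
Frobenius is horizontal~\cite{Ka73,BO}.
Explicitly, if $Y(z)=\sum_\alpha A_\alpha(t)z^\alpha/\alpha!$, there is a matrix $\Phi(z)$ over $W[[z_1,\dots,z_d]]$, with $\Phi(0)$ the matrix of $\Phi$, such that
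\begin{equation}\label{eq:horizontal}
Y(z)\Phi(0)=\Phi(z)Y^\sigma(z_1^p,\dots,z_d^p).
\end{equation}
\item
For a prime $\fq$ of $F$ above $p$, with residue field $\F_\fq$, let $\cC_\fq\subset\cH/\fq\cH$ be the image of $R^{2k}f_*\tau_{\le k}\Omega^\bullet$.
This step of the {\em conjugate filtration} is a subbundle, is stable under the connection, and commutes with base change~\cite[Section~2.3]{Ka72}.
\item
By the theorem of Mazur and Ogus~\cite{Maz},~\cite[Theorem~8.26]{BO}, if $t$ lies above $\fq$ then
\begin{equation}\label{eq:MO}
\overline{H_t\cap p^{-k}\Phi H_t}=\cC_\fq(\bar t),
\qquad
\overline{\{u\in H_t:\Phi u\in p^{k+1}H_t\}}=\overline{\Fil^{k+1}H_t}.
\end{equation}
\item
Let $e$ be the de Rham class of a cycle of codimension $j$ on a smooth projective variety over a number field $E$.
Then $\Phi e=p^je$ for all large $p$ and all embeddings $E\to W[1/p]$, see~\cite{Og,GM}.
\item
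The monodromy representation of a smooth projective family is semisimple.
Its invariants form a Hodge substructure, which is the image of the cohomology of any smooth projective compactification of the total space~\cite[4.1.1, 4.1.2 and~4.2.6]{De}.
\end{itemize}

The last fact has a crystalline consequence.

\begin{lem}\label{lem:fixed}
For $m=1,2$ the flat sections of $\cH^{\otimes m}$ over $S$ span the monodromy invariants over $\C$.
For all large $p$ and all $t\in\cS(W)$, their values span a $\Phi$-stable subspace of $H_t^{\otimes m}[1/p]$.
\end{lem}

\begin{proof}
Let $Z$ be a smooth projective compactification over $F$ of $X$, or of $X\times_SX$.
Restriction, followed by a K\"unneth projection if $m=2$, maps $H^{2km}_{\mathrm{dR}}(Z/F)$ to flat sections of $\cH^{\otimes m}$, and these span the invariants.
For large $p$ the variety $Z$ has a smooth projective model compatible with that of $X$, and both maps commute with Frobenius.
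\end{proof}

We also need the well-known fact that the Taylor coefficients of flat sections have heights of linear growth, see~\cite{An89}.
We include the proof, which is Dwork's argument, because uniformity in the point is essential.

\begin{lem}\label{lem:taylor}
For $s\in S(\Qb)$ and $M\ge1$, the tuple of all entries of the matrices $A_\alpha(s)/\alpha!$ with $|\alpha|\le M$ has height at most $c_1M(1+h(s))$.
\end{lem}

\begin{proof}
Put $B_\alpha=\Delta^{|\alpha|}A_\alpha$.
Increasing the $i$-th entry of $\alpha$ by one replaces $B_\alpha$ with
\[
\Delta\,\partial_iB_\alpha-|\alpha|(\partial_i\Delta)B_\alpha+B_\alpha\,\Delta A_i.
\]
Hence the entries of $B_\alpha$ lie in $\OO_F[x]$ and have degree $O(|\alpha|)$.
In each complex embedding, the absolute values of their coefficients have sum at most $|\alpha|!\exp(O(|\alpha|))$.
Note that $|\alpha|!\le d^{|\alpha|}\alpha!$.

Let $p$ be large and $t\in\cS(W)$.
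By Equation~\eqref{eq:duality} the matrix $p^{2k}\Phi(0)^{-1}$ is integral.
Induction on $j$ using Equation~\eqref{eq:horizontal} then shows that $p^{2kj}A_\alpha(t)/\alpha!$ is integral for $|\alpha|<p^j$.
Since this holds for every $t$, the polynomials $p^{2kj}B_\alpha/\alpha!$ have $p$-integral coefficients.
Thus a large prime $p\le M$ contributes a factor at most $M^{4k}$ to a common denominator $D_M\in\Z$ of the $B_\alpha/\alpha!$ with $|\alpha|\le M$.
Every other prime contributes at most its power in $M!$.
Chebyshev's estimate gives $\log D_M=O(M)$.

Now $A_\alpha/\alpha!$ is the quotient of $D_M\Delta^{M-|\alpha|}B_\alpha/\alpha!$ by $D_M\Delta^M$.
These polynomials have degree $O(M)$ and integral coefficients, of size $\exp(O(M))$ in each complex embedding.
Evaluating them at $s$ gives the bound.
\end{proof}

\section{The conjugate filtration}\label{sec:conjugate}

We need to know that $\cC_\fq$ imposes enough conditions, and that it has small degree.
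The first can be read off from the Hodge filtration.

\begin{lem}\label{lem:summand}
Let $t\in\cS(W)$ lie above $\fq$, and let $H_t=U\oplus U'$ with both summands $\Phi$-stable.
Then $\cC_\fq(\bar t)$ is the sum of its intersections with $\overline U$ and $\overline{U'}$.
The codimension of the former in $\overline U$ is at least the rank of $U\cap\Fil^{k+1}H_t$.
\end{lem}

\begin{proof}
Both modules on the left-hand sides of Equation~\eqref{eq:MO} split along $U\oplus U'$, which gives the first assertion.
Choose bases $(u_i)$ and $(v_i)$ of $U$ with $\Phi u_i=p^{a_i}v_i$.
Then $\cC_\fq(\bar t)\cap\overline U$ is spanned by the $\bar v_i$ with $a_i\le k$, while $\overline{\Fil^{k+1}H_t}\cap\overline U$ is spanned by the $\bar u_i$ with $a_i>k$.
The latter space contains the reduction of the saturated submodule $U\cap\Fil^{k+1}H_t$.
\end{proof}

Let $\rho$ be the rank of $\cC_\fq$.
Because $\F_\fq[x]$ is factorial, the line subbundle $\bigwedge^\rho\cC_\fq$ has a generator $\xi_\fq$ whose coordinates are polynomials without a common factor.
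These are the Pl\"ucker coordinates of $\cC_\fq$.
At every point of $\cS$ above $\fq$, the fibre of $\cC_\fq$ is defined by the linear equations $\xi_\fq\wedge y=0$.

\begin{lem}\label{lem:degree}
There is $c_0\ge1$ such that, for all large $p$ and all $\fq\mid p$, the coordinates of $\xi_\fq$ have degree at most $c_0p$.
\end{lem}

\begin{proof}
Restrict the family to the generic line $x=a+bu$, with parameter $u$, over an algebraic closure of $F(a,b)$.
Here $a$ and $b$ are $d$-tuples of indeterminates.
By semistable reduction~\cite{KKMS} there is a finite cover $Y\to\PP^1$ of the line, with $Y$ a smooth connected projective curve, over which the family has a projective semistable model $\bar f$.
The logarithmic Hodge sheaves $\mathcal E^{i,j}=R^j\bar f_*\Omega^i(\log)$ and the logarithmic de Rham sheaves are locally free, and the Hodge spectral sequence degenerates~\cite{St}.
Let $\cH_Y$ be the de Rham sheaf in degree $2k$.
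Our basis of $\cH$ gives an injection $\cH_Y\to\OO_Y(D)^r$ for some divisor $D$.

These objects and properties spread out, compatibly with base change, over a finitely generated domain containing $\OO_F[a,b]$.
For almost all $\fq$ its spectrum has a geometric point above the generic point of $\Spec\F_\fq[a,b]$.
We specialize to that point, keeping the notation.

By the logarithmic Cartier isomorphism, see~\cite[Theorem~4.12]{Kato} or~\cite{Il}, the $E_2$-terms of the conjugate spectral sequence are the pullbacks of the $\mathcal E^{i,j}$ by the absolute Frobenius of $Y$.
They are locally free, and their ranks add up to that of the abutment.
Hence the differentials vanish generically, and therefore vanish.
It follows that the pullback of $\cC_\fq$ extends to a subbundle of $\cH_Y$ of degree
\[
p\sum_{i\le k}\deg\mathcal E^{i,2k-i}.
\]
The Pl\"ucker map from $Y$ to projective space thus has degree at most
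\[
\rho\deg D-p\sum_{i\le k}\deg\mathcal E^{i,2k-i}\le c_0p,
\]
because the degrees of $D$ and $\mathcal E^{i,j}$ do not depend on $\fq$.
This map factors through the map $u\mapsto\xi_\fq(a+bu)$ on $\PP^1$.
Restriction to the generic line preserves the degrees of the coordinates of $\xi_\fq$ and creates no common factor.
So the degree of the latter map is the largest degree of a coordinate, and the lemma follows.
\end{proof}

\section{Congruences for flat sections}\label{sec:congruences}

Let $s\in S(\Qb)$, and let $E\subset\Qb$ be a finite Galois extension of $F$ containing its coordinates.
We call a nonzero vector $e\in H^{2k}_{\mathrm{dR}}(X_s/E)=E^r$ a {\em Frobenius class} if $\Phi e=p^ke$ for all large $p$ and all embeddings $E\to W[1/p]$.
The formal flat section through $e$ is
\[
\be(z)=\sum_\alpha\frac{A_\alpha(s)e}{\alpha!}\,z^\alpha\in E[[z]]^r,\qquad x=s+z.
\]
From now on the meaning of ``large $p$'' may depend on $s$, $e$ and $E$.
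In particular, such a prime is unramified in $E$, and $s$, $e$ and $1/\Delta(s)$ are $p$-integral.
Hence so are the coefficients of $\be$ of degree less than $p$.
We write $\fp$ for a prime of $E$ above $\fq$.

\begin{lem}\label{lem:congruence}
Let $e$ be a Frobenius class and let $p$ be large.
Modulo $\fp$ and terms of degree at least $p$, the section $\be$ lies in $\cC_\fq$.
\end{lem}

\begin{proof}
Since $e=p^{-k}\Phi e$, Equation~\eqref{eq:MO} gives $\bar e\in\cC_\fq(\bar s)$.
The image $v$ of the truncated section in the quotient by $\cC_\fq$ therefore has no constant term.
The quotient carries a connection, so in a local basis $v$ satisfies equations $\partial_iv=A_i'v$ modulo terms of degree at least $p-1$.
If $v\ne0$, its homogeneous part of least degree has degree strictly between $0$ and $p$, and all its partial derivatives vanish.
This is impossible.
\end{proof}

This congruence is useful only if it is not the reduction of an identity in characteristic zero.
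To make that precise, let $J$ be the kernel of
\[
\OO_E[x,y_1,\dots,y_r]\longrightarrow E[[z]][\lambda],\qquad P\longmapsto P\bigl(s+z,\lambda\be(z)\bigr),
\]
where $\lambda$ is an indeterminate, and put $\cB=\OO_E[x,y]/J$.
This ring is graded by the degree in $y$, and its part of degree zero is $\OO_E[x]$.
Since $\cB\otimes_{\OO_E}\Qb$ embeds in $\Qb[[z]][\lambda]$, it is a domain.
Hence $\cB/\fp\cB$ is a domain for almost all $\fp$, by~\cite[9.7.7]{EGA}.
For large $p$, then, $\cB/\fq\cB=\prod_{\fp\mid\fq}\cB/\fp\cB$ is a product of domains.

\begin{lem}\label{lem:form}
Let $e$ be a Frobenius class.
Suppose that, over $\C$, it is a multiple of a primitive rational class of type $(k,k)$ with infinite monodromy orbit.
Then for all large $p$ and all $\fq\mid p$ there is $\ell\in\OO_F[x,y]$, a linear form in $y$ of degree at most $c_0p$ in $x$, which vanishes on $\cC_\fq$ and is not a zero divisor in $\cB/\fq\cB$.
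\end{lem}

\begin{proof}
Let $\Gamma$ be the monodromy group at $s$.
Let $\mathcal A\subset\End(E^r)$ be the commutant of the values at $s$ of the flat endomorphisms of $\cH$ over $S$, and put $U=\mathcal Ae$.
Identify $\End\cH$ with $\cH^{\otimes2}$ by means of $Q$.
By Lemma~\ref{lem:fixed}, semisimplicity and the double commutant theorem, $\mathcal A\otimes\C$ is the span of $\Gamma$.
Thus $U\otimes\C$ is the span of $\Gamma e$.

The commutant of $\Gamma$ is a rational Hodge substructure of $\End H^{2k}(X_s)$, and hence so is its own commutant.
Therefore $U\otimes\C$ comes from a rational Hodge substructure of the primitive cohomology.
There $\pm Q$ is a polarization, and so $E^r=U\oplus U^\perp$.
Moreover $U\cap\Fil^{k+1}\ne0$.
Indeed, otherwise this substructure would have type $(k,k)$.
Then $\Gamma$ would preserve a lattice and a definite form on it, and $\Gamma e$ would be finite.

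Let $p$ be large, and embed $E$ in $W[1/p]$ so as to induce $\fp$.
By Lemma~\ref{lem:fixed} and Equation~\eqref{eq:duality}, conjugation by $\Phi$ preserves the span of the flat endomorphisms, and hence that of $\mathcal A$.
As $\Phi e=p^ke$, the span of $U$ is $\Phi$-stable, and then so is the span of $U^\perp$.
The projection onto $U$ is $p$-integral, so Lemma~\ref{lem:summand} applies to the lattices in these two spans.
It shows that
\begin{equation}\label{eq:notin}
\overline U\not\subset\cC_\fq(\bar s).
\end{equation}

Let $\mathcal L$ be the $\F_\fq$-span of the coordinates of $\xi_\fq\wedge y$.
An element of $\mathcal L$ which is zero in $\cB/\fp\cB$ is the reduction of a linear form $\ell'\in J$.
Continuing the identity $\ell'(x,\be)=0$ analytically along loops, we find that $\ell'(s,y)$ vanishes on $\Gamma e$, and hence on $U$.
By Equation~\eqref{eq:notin}, the elements of $\mathcal L$ which are zero in $\cB/\fp\cB$ thus form a proper subspace.
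There are at most $[E:F]<p$ primes $\fp$ above $\fq$, so these subspaces do not cover $\mathcal L$.
We take for $\ell$ a lift, of the same degrees, of an element outside all of them.
Lemma~\ref{lem:degree} bounds its degree in $x$.
\end{proof}

\section{Interpolation determinants}\label{sec:det}

The goal of this section is Lemma~\ref{lem:det}, which converts congruences along $\be$ into a lower bound for $h(s)$.
We keep a Frobenius class $e$ at $s$ fixed.

Let $R_j$ be the dimension of the $F(x)$-span of the monomials $\be^a$ of degree $j$ in the coordinates of $\be$.
Fix a monomial order, and let $\Lambda_j$ be the set of exponents $a$ of degree $j$ such that $\be^a$ is not in the span of smaller monomials of the same degree.
The corresponding monomials form a basis, so $|\Lambda_j|=R_j\le(j+1)^{r-1}$.
Multiplication by a nonzero coordinate of $\be$ shows that $R_j\le R_{j+1}$.
A divisor of a basis monomial is again a basis monomial.
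Writing $a\in\Lambda_K$ as $2b+\epsilon$ with $\epsilon\in\{0,1\}^r$ therefore gives $R_K\le2^rR_{\lfloor K/2\rfloor}$, whence
\begin{equation}\label{eq:hilbert}
R_j\ge2^{-r}R_K\qquad\text{for $j\ge K/2$.}
\end{equation}

Our zero estimate combines Shidlovsky's Wronskian argument with a theorem of Waldschmidt~\cite[Section~7.5]{Wa}.
The latter states that if a finite subset of $\C^d$ lies on no hypersurface of degree less than $\omega$, then a nonzero polynomial vanishing to order at least $m$ at each of its points has degree at least $m\omega/d$.
By Galois descent it applies to the set of conjugates of $s$ over $F$, with $\omega=\omega(s)$.

\begin{lem}\label{lem:zero}
Let $P\in F[x,y]$ be homogeneous of degree $K$ in $y$ and of degree at most $T$ in $x$.
If $u=P(s+z,\be(z))$ is not zero, then its order $\nu$ at $z=0$ satisfies
\[
\nu\le dR_KT/\omega(s)+O(1),
\]
where the implied constant is independent of $P$ and $T$.
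\end{lem}

\begin{proof}
Let $\cM\subset E[[z]]$ be the $\OO(S)$-module generated by the monomials of degree $K$ in $\be$.
It has rank $R_K$ and is stable under the $\partial_i$.
Let $\cM'$ be the submodule generated by $u$ and all its derivatives, and let $m\le R_K$ be its rank.
A finitely generated module with a connection in characteristic zero is projective, so $\cM'$ is projective.
The $F(x)$-span of the derivatives of order at most $j$ grows strictly with $j$ until it stabilizes.
Hence $u$ has derivatives $u_1,\dots,u_m$, of orders less than $m$, which are linearly independent over $F(x)$.

The image of the multiplication map $\cM'\otimes_{\OO(S)}E[[z]]\to E[[z]]$ is a nonzero ideal stable under the $\partial_i$, so the map is surjective.
It is therefore the first coordinate function in some basis of the free module on the left.
In that basis, the first coordinate of each $u_i\otimes1$ has order at least $\nu-m$.
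Consequently, the section $u_1\wedge\dots\wedge u_m$ of $\bigwedge^m\cM'$ vanishes at $s$ to order at least $\nu-m$.

Fix, independently of $P$, an injective $\OO(S)$-linear map $\cM\to\OO(S)^{R_K}$.
The images of the $u_i$ form a matrix of rank $m$.
After multiplication by a fixed power of $\Delta$ its entries are polynomials of degree at most $T+O(1)$.
A nonzero $m\times m$ minor is then a polynomial in $F[x]$ of degree at most $R_KT+O(1)$.
It vanishes to order at least $\nu-R_K$ at $s$, and hence at all conjugates of $s$.
Waldschmidt's theorem completes the proof.
\end{proof}

For positive integers $K$ and $T$, let $\cP$ be the free $\OO_F$-module whose basis consists of the monomials $x^my^a$ with $|m|\le T$ and $a\in\Lambda_K$.
Its rank is
\[
N=R_K\binom{T+d}{d}.
\]
We say that $P\in\OO_F[x,y]$ is {\em divisible by $\fq^\mu$ along $\be$} if every coefficient of degree at most $T/K$ of $P(s+z,\be(z))$ has valuation at least $\mu$ at every $\fp\mid\fq$.

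\begin{lem}\label{lem:det}
Suppose that $dKR_K<\omega(s)$, and that $T$ is sufficiently large in terms of $s$, $e$, $E$ and $K$.
Let $\varepsilon>0$, and let $\Pi$ be a finite set of primes $p>T/K$, each with an integer $\mu_p\ge1$.
Suppose that, for every $p\in\Pi$ and every $\fq\mid p$, the module $\cP$ contains at least $\varepsilon N$ elements which are linearly independent modulo $\fq$ and divisible by $\fq^{\mu_p}$ along $\be$.
Then
\[
\varepsilon\sum_{p\in\Pi}\mu_p\log p\le c_2T\bigl(1+h(s)\bigr).
\]
\end{lem}

\begin{proof}
Put $M=\lfloor T/K\rfloor$.
Consider the $F$-linear map which sends $P\in\cP\otimes F$ to the coefficients of degree at most $M$ of $P(s+z,\be(z))$.
By the choice of $\Lambda_K$ and Lemma~\ref{lem:zero}, it is injective for large $T$.
After tensoring with $E$, this says that the matrix with entries
\[
\tau\bigl([z^\alpha]\,(s+z)^m\be(z)^a\bigr)
\]
has rank $N$.
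Here the rows are indexed by the basis $x^my^a$ of $\cP$, and the columns by $\tau\in\Gal(E/F)$ and $|\alpha|\le M$.
Let $\Theta\in E$ be a nonzero $N\times N$ minor.

By Lemma~\ref{lem:taylor} each column has height at most
\[
T\bigl(h(s)+\log2\bigr)+K\bigl(c_1M(1+h(s))+h(e)+\log r\bigr)+dK\log(M+1).
\]
The height of $\Theta$ is at most $\log N!$ plus the sum of the heights of its columns.
Since $KM\le T$ and $\log N=O(\log T)$, for large $T$ we obtain
\[
h(\Theta)\le c_2NT\bigl(1+h(s)\bigr),\qquad c_2=c_1+2.
\]

Now let $p\in\Pi$ and $\fq\mid p$.
As $p>T/K$, the prime $p$ is large and all entries of the matrix are $p$-integral.
Complete the given elements to a basis of $\cP$ localized at $\fq$.
This multiplies $\Theta$ by a $\fq$-adic unit, and makes at least $\varepsilon N$ rows divisible by $\fq^{\mu_p}$.
Thus $\Theta$ is divisible by $p^{\lceil\varepsilon N\rceil\mu_p}$ at every prime of $E$ above $p$.
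It follows that
\[
h(\Theta)=h(1/\Theta)\ge\varepsilon N\sum_{p\in\Pi}\mu_p\log p,
\]
and comparing the two bounds gives the result.
\end{proof}

Note that neither the height of $e$ nor the set of primes excluded in Section~\ref{sec:congruences} appears in the conclusion.
They only affect how large $T$ must be.

\section{The logarithmic bound}\label{sec:log}

We now apply Lemma~\ref{lem:det} to powers of the form $\ell$ of Lemma~\ref{lem:form}.
Because $\ell$ has degree $O(p)$, a power of exponent about $T/p$ fits into $\cP$.
The logarithm arises from the sum of $(\log p)/p$.

\begin{thm}\label{thm:log}
Let $X\to S$ be a smooth projective family over an open subset of $\A^d_F$.
There is $c>0$ such that every exceptional point $s\in S(\Qb)$ satisfies
\[
1+h(s)\ge c\log\omega(s).
\]
\end{thm}

\begin{proof}
Treating the components of $X$ separately, we may assume that the relative dimension is pure.
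Take a cycle on $X_s$ whose class has infinite orbit, and enlarge $E$ so that it is defined over $E$.
The primitive components in the Lefschetz decomposition of its class are multiples of rational Hodge classes, and one of them has infinite orbit.
Call it $e$, and let $2k\le n$ be its degree.
Since $\Phi\eta=p\eta$ and the decomposition is unique, $e$ is a Frobenius class.
There are finitely many possibilities for $k$, so we may regard it as fixed.

Put $K=\lfloor(\omega(s)/d)^{1/r}\rfloor-1$, so that $dKR_K<\omega(s)$.
We may assume that $\sqrt K>4c_0$, since otherwise $\omega(s)$ is bounded.
Choose a nonzero $g\in\OO_F[x]$ such that, modulo $J$, the product of $g$ with any monomial of degree $K$ in $y$ is an $\OO_F[x]$-linear combination of the $y^a$ with $a\in\Lambda_K$.
Let $T$ be large, and set
\[
\Pi=\Bigl\{p:\frac{T}{\sqrt K}<p\le\frac{T}{4c_0}\Bigr\},\qquad\mu_p=\Bigl\lfloor\frac{T}{4c_0p}\Bigr\rfloor.
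\]
Then $1\le\mu_p\le K/2$ for $p\in\Pi$.

Fix $p\in\Pi$ and $\fq\mid p$, write $\mu=\mu_p$, and take $\ell$ from Lemma~\ref{lem:form}.
By Lemma~\ref{lem:congruence} it is divisible by $\fq$ along $\be$.
Hence the polynomials
\begin{equation}\label{eq:rows}
g\,\ell^\mu x^my^b,\qquad|m|\le T/2,\quad b\in\Lambda_{K-\mu},
\end{equation}
are divisible by $\fq^\mu$ along $\be$.
Rewriting them modulo $J$ in terms of $\Lambda_K$ gives coefficients of degree at most $3T/4+O(1)$ in $x$, where the constant is independent of $T$ and $p$.
So they are congruent modulo $J$ to elements of $\cP$.
By Equation~\eqref{eq:hilbert} there are at least $2^{-r-d-1}N$ of them.

We claim that these elements of $\cP$ are linearly independent modulo $\fq$.
For $j\le K$ the monomials with exponents in $\Lambda_j$ define an injection of $\OO_F[x]^{R_j}$ into the part of degree $j$ of $\cB$.
Its cokernel is finitely generated over $\OO_F[x]$, and so has no $p$-torsion for large $p$.
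The map therefore remains injective modulo $\fq$.
Since neither $g$ nor $\ell$ is a zero divisor in $\cB/\fq\cB$, the polynomials in Equation~\eqref{eq:rows} are linearly independent over $\F_\fq$ in that ring.
This proves the claim.

Now Lemma~\ref{lem:det}, together with $\mu_p\ge T/(8c_0p)$, gives
\[
\frac{2^{-r-d-1}}{8c_0}\sum_{p\in\Pi}\frac{\log p}{p}\le c_2\bigl(1+h(s)\bigr).
\]
By Mertens's theorem the sum is $\frac12\log K-\log(4c_0)+O(1)$, with an absolute constant.
The theorem follows from the choice of $K$.
\end{proof}

\section{The polynomial bound}\label{sec:power}

When $\cC_\fq$ imposes more than $d$ independent conditions, a count of dimensions produces congruences at primes much larger than $T$.

By semisimplicity, $Q$ is nondegenerate on the monodromy invariants in $H^{2k}(X_s,\Q)$.
We call their orthogonal complement $V$ the {\em variable cohomology.}
It is the fibre of a variation of Hodge structure, so the numbers
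\[
w=\dim V,\qquad\kappa=\dim\Fil^{k+1}(V\otimes\C)
\]
do not depend on $s$.

\begin{thm}\label{thm:power}
Suppose that the Zariski closure of the monodromy group of $V$ contains $\SO(V,Q)$, and that $\kappa>d$.
There is $c>0$ such that
\[
1+h(s)\ge c\,\omega(s)^{(\kappa-d)/(dw)}
\]
whenever $s\in S(\Qb)$ and $X_s$ carries a cycle of codimension $k$ whose class is not invariant under monodromy.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:fixed} the orthogonal projection onto $V$ is a flat endomorphism $\pi$ of $\cH$ over $S$.
It preserves the Hodge filtration.
For large $p$ it is $p$-integral, and it commutes with $\Phi$ at every $t\in\cS(W)$, by the same lemma and Equation~\eqref{eq:duality}.
Let $e$ be the image of the cycle class under $\pi$.
It is a Frobenius class, and $\pi\be=\be$.

As $w\ge2\kappa\ge4$, the representation $V$ is absolutely irreducible, and so $Q$ is proportional to a polarization on it.
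Since $e$ is a nonzero multiple of a rational Hodge class, $Q(e,e)\ne0$.
Hence the cone over the monodromy orbit of $e$ is Zariski dense in $V\otimes\C$, and the same holds for the values of $\be$ near $s$.
By analytic continuation, a form over $F(x)$ which vanishes on $\be$ vanishes on the whole image of $\pi$.
Therefore
\[
R_K=\binom{K+w-1}{w-1}.
\]
Put $K=\lfloor(\omega(s)/d)^{1/w}\rfloor-1$, so that $dKR_K<\omega(s)$.
As before, we may assume that $K$ exceeds any given constant.

Let $T$ be large, let $p>T/K$, and let $\fq\mid p$.
By Lemma~\ref{lem:summand} the rank $\rho'$ of $\pi\cC_\fq$ is at most $w-\kappa$.
The generic fibre of $\cC_\fq$ is spanned by vectors whose nonzero entries are, up to sign, coordinates of $\xi_\fq$.
Applying $\pi$ and clearing its denominator, we obtain a basis $v_1,\dots,v_{\rho'}$ of the generic fibre of $\pi\cC_\fq$ whose entries are polynomials of degree at most $c_3p$.
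We take $c_3$ to be an integer.
Consider the $\F_\fq$-linear map
\begin{equation}\label{eq:restriction}
\cP/\fq\cP\longrightarrow\F_\fq[x,u_1,\dots,u_{\rho'}],\qquad
P\longmapsto P\Bigl(x,\sum_iu_iv_i(x)\Bigr).
\end{equation}
If $P$ is in its kernel, then $P(x,\pi y)$ vanishes on the generic fibre of $\cC_\fq$, and hence on the total space of $\cC_\fq$, which is an integral scheme.
By Lemma~\ref{lem:congruence} any lift of $P$ to $\cP$ is then divisible by $\fq$ along $\be$.

The image of the map in Equation~\eqref{eq:restriction} consists of forms of degree $K$ in the $u_i$, of degree at most $T+c_3Kp$ in $x$.
Its dimension is thus at most
\[
\binom{T+c_3Kp+d}{d}(K+1)^{w-\kappa-1}
\le(w-1)!\,\Bigl(1+\frac{c_3Kp}{T}\Bigr)^dK^{-\kappa}N.
\]
For $p\le c_4TK^{\kappa/d-1}$ this is at most $(w-1)!\,(K^{-\kappa/d}+c_3c_4)^dN$.
That is less than $N/2$ if $c_4$ is small enough and $K$ is large enough.
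So Lemma~\ref{lem:det} applies with $\varepsilon=1/2$ and $\mu_p=1$ to all primes with $T/K<p\le c_4TK^{\kappa/d-1}$.
Dividing by $T$ and letting $T$ tend to infinity, the prime number theorem yields
\[
c_4K^{\kappa/d-1}-K^{-1}\le2c_2\bigl(1+h(s)\bigr),
\]
which implies the assertion.
\end{proof}

\section{Applications and examples}\label{sec:applications}

In this last section we remove the restriction on the base, and then look at some classical families.

\begin{cor}\label{cor:northcott}
Let $X\to S$ be a smooth projective family over a smooth irreducible quasi-projective variety over $\Qb$, and let $h$ be the height given by a projective embedding of $S$.
For every $B$, the exceptional points with $h(s)\le B$ are not Zariski dense in $S$.
If $S$ is a curve, there is $c>0$ such that all exceptional points satisfy $1+h(s)\ge c\log[\Q(s):\Q]$.
\end{cor}

\begin{proof}
If $S$ is a point there are no exceptional points.
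Otherwise, shrinking $S$ does not change the monodromy group.
So we may assume that there is a finite \'etale map $\varphi$ from $S$ onto an open subset $S'$ of $\A^d$, with everything defined over a number field $F$.
If $s$ is exceptional, then $s'=\varphi(s)$ is exceptional for the composite family $X\to S'$, and $h(s')=O(1+h(s))$.
Theorem~\ref{thm:log} gives the assertion for curves.

In general it shows that $\omega(s')\le\Omega$ whenever $h(s)\le B$, for some integer $\Omega$.
The polynomials over $F$ of degree at most $\Omega$ which vanish at $s'$ then form a nonzero vector space.
It is the annihilator of the span of the conjugates of the vector $(s'^m)_{|m|\le\Omega}$.
That span is defined over $F$ and has a basis of vectors of bounded height, so it is an $F$-rational point of bounded height on a Grassmannian.
Only finitely many such spaces occur, and hence the points $s'$ lie on finitely many hypersurfaces.
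\end{proof}

The corollary can be applied again to the smooth strata of the Zariski closure of those exceptional points.
By Noetherian induction we obtain finitely many smooth irreducible locally closed subvarieties $S_j$, such that each point of height at most $B$ lies on some $S_j$ and is not exceptional for the family restricted to $S_j$.
At such a point the divisor classes are precisely the Hodge classes in the part of $H^2$ with finite monodromy over $S_j$.
On a finite cover of $S_j$ that part is a constant Hodge structure~\cite[4.1.2]{De}.
For instance, the smooth surfaces of a given degree in $\PP^3$ whose equations have height at most $B$ have only finitely many N\'eron--Severi lattices, whatever their fields of definition.

For pencils we have the following stronger statement.

\begin{cor}\label{cor:pencil}
Let $\{f_0+sf_1=0\}$ be a Lefschetz pencil of surfaces of degree $\delta\ge5$ in $\PP^3$, defined over $\Qb$, and put
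\[
\theta=\frac{\binom{\delta-1}{3}-1}{\delta^3-4\delta^2+6\delta-3}.
\]
There is $c>0$ such that every $s\in\Qb$ for which the surface is smooth of Picard number greater than one satisfies
\[
1+h(s)\ge c\,[\Q(s):\Q]^{\theta}.
\]
\end{cor}

\begin{proof}
The pencil has the same monodromy group as the universal family.
That group has finite index in the orthogonal group of the primitive lattice~\cite{Be}, which is indefinite.
By Borel's density theorem its Zariski closure contains the special orthogonal group.
Hence the variable cohomology is the primitive cohomology, for which $w=\delta^3-4\delta^2+6\delta-3$ and $\kappa=\binom{\delta-1}{3}\ge4$.
Theorem~\ref{thm:power} applies with $k=d=1$.
\end{proof}

The exponent $\theta$ equals $3/52$ for quintics and $3/35$ for sextics, and tends to $1/6$ as $\delta$ grows.

Finally, we return to the square of the Legendre curve.
Its variable cohomology is the symmetric square of $H^1$, the Zariski closure of the monodromy group is $\SO_3$, and $\kappa=d=1$.
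For an odd prime $l$, let $\lambda$ correspond to a curve with complex multiplication by $\Z+l\,\Z[i]$.
This point is exceptional, and its degree is at least the class number of that order, which is at least $(l-1)/2$.
The curve is $l$-isogenous to the one with $j$-invariant $1728$, and so $h(\lambda)=O(\log l)$.
Thus the order of growth in Theorem~\ref{thm:log} is best possible, and no positive power of $\omega(s)$ can be obtained in Theorem~\ref{thm:power} when $\kappa=d=1$.

\end{document}
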